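\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathrm{G}_2}
\newcommand{\Spin}{\mathrm{Spin}(7)}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ph}{\varphi}
\newcommand{\ps}{\psi}
\newcommand{\dd}{\mathrm d}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\arsinh}{arsinh}

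\begin{document}

\title{Lines of periods on compact $\G$~manifolds \\ and an application to noncompactness of moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact manifold with holonomy $\G$ and $b^3(M)\geq 2$. We deform the $\G$-structure so that its cohomology class moves along a straight line on which the pairing with $p_1(M)$ is constant. We prove that every such deformation leaves all compact subsets of the moduli space at both ends. At least one end occurs at a finite nonzero class, and there the curvature blows up relative to the diameter. Consequently a component of the moduli space of unit volume holonomy $\G$ metrics is compact only if it is a point. We also show that a complete component embeds by its periods as a convex domain. For holonomy $\Spin$ we give conditions on the cohomology ring that force every component to be noncompact, or incomplete.
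\end{abstract}

\tableofcontents

\section{Introduction} \label{sec:intro}

Let $M$ be a compact $7$-manifold and let $\ph$ be a positive $3$-form on $M$, with induced metric $g$ and dual $4$-form $\ps=\ast\ph$. The $\G$-structure $\ph$ is \emph{torsion-free} when it is parallel. In that case $g$ is Ricci-flat, and its holonomy is all of $\G$ exactly when $\pi_1(M)$ is finite.

A basic problem is to understand how the topology of $M$ constrains such structures. Chan--Karigiannis--Tsang~\cite{CKT} approached it through Hodge theory and proved that most triple Massey products vanish. The remaining ones can be nonzero, as Mart\'in-Merch\'an showed~\cite{MM}. Formality also fails for holonomy $\Spin$; see~\cite{Baz}.

In this paper we study how the topology constrains the \emph{deformations} of $\ph$. By a theorem of Joyce, the class $[\ph]\in H^3(M)$ can be moved a little in any direction. We ask what happens when one keeps going. The deformation might stop for a harmless reason: the metrics might stay in a compact family while the diffeomorphisms identifying them diverge. This does happen on the flat torus (Remark~\ref{rmk:torus}). We show that for full holonomy it never happens along a line, because of the first Pontryagin class.

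Let $\cM$ be the space of torsion-free $\G$-structures inducing a given orientation on $M$, modulo scaling and orientation preserving diffeomorphisms. Our main result is the following.

{\bf Theorem~\ref{thm:main}.} {\em Let $(M,\ph)$ be compact with holonomy $\G$, and let $0\neq\eta\in H^3(M)$ satisfy $p_1(M)\cdot\eta=0$. Let $\ph_t$, for $t_-<t<t_+$, be the maximal deformation of $\ph$ through torsion-free structures with $[\ph_t]=[\ph]+t\eta$.
\begin{itemize}\setlength\itemsep{-1mm}
\item As $t\to t_\pm$, the structure $\ph_t$ leaves every compact subset of $\cM$.
\item At least one of $t_\pm$ is finite.
\item At each finite endpoint, $\diam(g_t)^2\,\sup|\Rm(g_t)|\to\infty$.
\end{itemize}}

A class $\eta$ as in the theorem exists whenever $b^3(M)\geq2$. We therefore obtain:

{\bf Corollary~\ref{cor:noncompact}.} {\em Let $M$ be compact with holonomy $\G$. If $b^3(M)\geq2$, then no connected component of $\cM$ is compact.}

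When $b^3(M)=1$ the space $\cM$ is discrete, so this determines exactly which components are compact. We also prove that a component that is complete for the $L^2$ metric satisfies a global Torelli theorem (Theorem~\ref{thm:complete}). In dimension eight the argument is different and needs a topological hypothesis.

{\bf Theorem~\ref{thm:spin7}} (abridged){\bf.} {\em Let $N$ be compact with holonomy $\Spin$. If $\alpha^4\leq0$ for some nonzero $\alpha\in H^2(N,\Q)$, or if $\chi(N)\leq-720$, then no component of its moduli space is compact. If the inequality is strict, then no component is complete.}

The local theory that we use is due to Joyce~\cite{Joyce} and Hitchin~\cite{Hitchin}. The Hessian geometry of the moduli space was developed by Karigiannis--Leung~\cite{KL}. Langlais~\cite{Langlais} gave a criterion for a degeneration to lie at finite distance, and deduced that the moduli spaces of generalized Kummer manifolds are incomplete. Crowley--Goette--Hertl~\cite{CGH} found a component that is not aspherical. Metrics built by gluing come with a degeneration by construction. Theorem~\ref{thm:main} assumes nothing about how the metric was obtained. Noncompactness of moduli spaces is also one of the expectations of Ooguri--Vafa~\cite{OV}. Here the overall scale, which is trivially a noncompact direction, has been divided out.

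Two of the ideas are borrowed. Playing an invariant convex function against a flat connection is classical in Hessian geometry~\cite{Koszul,SY}. Our use of $p_1$ is modelled on Wilson's use of $c_2$ on the K\"ahler cone of a Calabi--Yau threefold~\cite{Wilson}.

\begin{rmk} \label{rmk:scope}
These results fall short of the main question behind~\cite{CKT}, which is to find new obstructions to the \emph{existence} of a holonomy $\G$ metric. We obtain no such obstruction. We also do not prove that $\cM$ has infinite diameter, and we do not identify the limits of the degenerating metrics.
\end{rmk}

{\bf Organization of the paper.} Section~\ref{sec:slice} recalls the local theory and constructs a slice of Teichm\"uller space carrying an invariant strictly concave function. Section~\ref{sec:lines} proves the main theorem. Section~\ref{sec:applications} gives the applications to $\G$ moduli spaces and treats holonomy $\Spin$.

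{\bf Notation and conventions.} Manifolds are connected and without boundary, and cohomology has real coefficients unless stated otherwise. For classes of complementary degree, $a\cdot b$ is the integral of their cup product. We use the orientation conventions of~\cite{Joyce}, which differ by a sign from those of~\cite{CKT}, and we normalize $|\Rm|$ as in~\cite{Joyce}. The $L^2$ norm is written $\|\cdot\|$.

\section{A natural slice of Teichm\"uller space} \label{sec:slice}

Until Section~\ref{sec:spin7}, $M$ is a compact oriented $7$-manifold that carries a holonomy $\G$ metric. Then $\pi_1(M)$ is finite, so every torsion-free $\G$-structure on $M$ has holonomy $\G$.

\subsection{Periods, volume, and curvature}

Let $\mathcal X$ be the set of torsion-free $\G$-structures inducing the given orientation, with the $C^\infty$ topology. Put
\[
\cT=\mathcal X/\Diff_0(M),\qquad \Gamma=\Diff^+(M)/\Diff_0(M),\qquad \cM=\cT/(\Gamma\times\R_+),
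\]
where $\R_+$ acts by scaling. The \emph{period map} $\pi:\cT\to H^3(M)$ is $\pi(\ph)=[\ph]$, and $V:\cT\to\R_+$ is the total volume. We need three known results.

\begin{thm}[Joyce, Ebin] \label{thm:joyce}
The space $\cT$ is a Hausdorff smooth manifold and $\pi$ is a local diffeomorphism. The group $\Gamma$ acts properly on $\cT$.
\end{thm}
\begin{proof}
The manifold structure and the statement about $\pi$ are~\cite[Theorem 10.4.4]{Joyce}. The rest holds because the diffeomorphism group acts properly on the space of metrics~\cite{Ebin}.
\end{proof}

We use $\pi$ to identify each tangent space of $\cT$ with $H^3(M)$. Since $b^1(M)=0$, the harmonic representative of a class $\eta$ at $\ph$ has the form $c\,\ph+\eta_{27}$, where $c$ is a constant and $\eta_{27}\in\Omega^3_{27}$.

\begin{thm}[Hitchin] \label{thm:hitchin}
Along a path in $\cT$ with periods $[\ph]+t\eta$, at $t=0$ we have
\begin{equation} \label{eq:variation}
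V'=\tfrac13\,\eta\cdot[\ps],\qquad V''=\tfrac49\|c\,\ph\|^2-\tfrac13\|\eta_{27}\|^2 .
\end{equation}
\end{thm}
\begin{proof}
These are the first and second variations of the volume functional. See~\cite{Hitchin} and~\cite{KL}.
\end{proof}

\begin{thm}[Joyce] \label{thm:p1}
Define the linear functional $P:H^3(M)\to\R$ by $P(a)=-8\pi^2\,p_1(M)\cdot a$. Then every $\ph\in\mathcal X$ satisfies
\begin{equation} \label{eq:p1}
P([\ph])=\int_M|\Rm|^2\,\vol>0 .
\end{equation}
\end{thm}
\begin{proof}
This is the Chern--Weil identity of~\cite[Section 10.2]{Joyce}. The integral is positive because the holonomy is $\G$.
\end{proof}

\subsection{The slice and its concave function}

\begin{defn}
The \emph{Pontryagin slice} is
\[
\cS=\{\ph\in\cT:\ P([\ph])=1\}.
\]
We define $u=V^{3/7}|_{\cS}$. For $\eta\in T_\ph\cS=\ker P$ we put $\cG(\eta,\eta)=\|\eta_{27}\|^2/V$.
\end{defn}

By~\eqref{eq:p1}, each orbit of $\R_+$ meets $\cS$ exactly once. The functional $P$ is preserved by $\Gamma$. Hence $\Gamma$ preserves $\cS$, and
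\[
\cM=\cS/\Gamma .
\]
The period map restricts to a local diffeomorphism from $\cS$ to the affine hyperplane $\{P=1\}$. Let $D$ be the pullback of the flat connection of this hyperplane. Its geodesics are the paths whose periods are affine functions of the parameter. The group $\Gamma$ preserves $D$, $u$, and $\cG$.

The form $\cG$ is a Riemannian metric on $\cS$. Indeed, if $\eta_{27}=0$ then $\eta=c[\ph]$, and $P(\eta)=0$ gives $c=0$. When $\cS$ is identified with $\{V=1\}$ by scaling, $\cG$ becomes the usual $L^2$ metric on the periods.

The function $u$ has a direct geometric meaning. The quantity
\[
\cE=V^{-3/7}\int_M|\Rm|^2\,\vol
\]
is scale invariant, and~\eqref{eq:p1} gives
\begin{equation} \label{eq:E}
\cE=1/u\quad\text{on }\cS .
\end{equation}

\begin{lemma} \label{lemma:concave}
Along a $D$-geodesic with velocity $\eta$ we have
\begin{equation} \label{eq:concave}
u'=u\,\frac{\eta\cdot[\ps]}{[\ph]\cdot[\ps]},\qquad u''=-\tfrac17\,u\,\cG(\eta,\eta).
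\end{equation}
In particular, $u$ is strictly concave along every nonconstant $D$-geodesic.
\end{lemma}
\begin{proof}
The first formula follows from~\eqref{eq:variation} and $[\ph]\cdot[\ps]=\|\ph\|^2=7V$. For the second, \eqref{eq:variation} gives $V'=\frac73cV$ and $V''=\frac{28}9c^2V-\frac13\|\eta_{27}\|^2$. Therefore
\[
\frac{u''}{u}=\frac37\,\frac{V''}{V}-\frac{12}{49}\Big(\frac{V'}{V}\Big)^2
=\frac43c^2-\frac{\|\eta_{27}\|^2}{7V}-\frac43c^2
=-\frac17\,\cG(\eta,\eta). \qedhere
\]
\end{proof}

\begin{cor} \label{cor:critical}
A point $\ph\in\cS$ is critical for $\cE$ if and only if $[\ps]$ is a multiple of $p_1(M)$. Every critical point of $\cE$ is a nondegenerate local minimum.
\end{cor}
\begin{proof}
By~\eqref{eq:concave}, $\dd u=0$ if and only if $[\ps]$ annihilates $\ker P$. By Poincar\'e duality this means that $[\ps]$ is a multiple of $p_1(M)$. At such a point the Hessian of $\cE=1/u$ is $\frac17\cE\,\cG$.
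\end{proof}

\section{Degeneration along lines of periods} \label{sec:lines}

\subsection{Lines are not recurrent}

The quotient map $\cS\to\cM$ is open and $\cS$ is locally compact. So every compact subset of $\cM$ is contained in the image of a compact subset of $\cS$.

\begin{prop} \label{prop:diverge}
Let $\gamma:(t_-,t_+)\to\cS$ be a nonconstant maximal $D$-geodesic. Then the image of $\gamma(t)$ in $\cM$ leaves every compact set as $t\to t_\pm$.
\end{prop}
\begin{proof}
By reversing the parameter, it is enough to treat $t_+$. Since $u\circ\gamma$ is positive and concave, it has a limit $L\in[0,\infty]$ as $t\to t_+$.

Suppose the claim fails. Then there are $t_k\to t_+$ and $h_k\in\Gamma$ such that the points $h_k\gamma(t_k)$ lie in a compact subset of $\cS$. Let $\lambda_k>0$ be the $\cG$-length of $\gamma'(t_k)$. The vectors
\[
v_k=\lambda_k^{-1}(h_k)_*\gamma'(t_k)
\]
have unit length. After passing to a subsequence, they converge to a unit vector $v\in T\cS$.

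Let $\sigma$ be the $D$-geodesic with initial velocity $v$, and choose $\varepsilon>0$ such that $\sigma$ is defined on $[0,\varepsilon]$. For large $k$, the $D$-geodesic $\sigma_k$ with initial velocity $v_k$ is also defined on $[0,\varepsilon]$, and $\sigma_k\to\sigma$. Because $h_k$ preserves $D$ and $\gamma$ is maximal, we have $t_k+\varepsilon/\lambda_k<t_+$ and
\[
\sigma_k(s)=h_k\,\gamma(t_k+s/\lambda_k)\qquad\text{for }0\leq s\leq\varepsilon .
\]
The parameters $t_k+s/\lambda_k$ lie in $[t_k,t_+)$, so they tend to $t_+$. As $u$ is $\Gamma$-invariant,
\[
u(\sigma(s))=\lim_{k\to\infty}u\big(\gamma(t_k+s/\lambda_k)\big)=L\qquad\text{for }0\leq s\leq\varepsilon .
\]
Thus $u$ is constant along a nonconstant $D$-geodesic. This contradicts Lemma~\ref{lemma:concave}.
\end{proof}

\subsection{Blow-up of curvature}

We use the following standard form of the compactness theorem for Einstein metrics~\cite{Anderson}. A sequence of compact Ricci-flat $n$-manifolds with diameter $1$, uniformly bounded curvature, and volume bounded below by a positive constant has a subsequence that converges smoothly, after pulling back by diffeomorphisms, to a compact Riemannian manifold.

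\begin{lemma} \label{lemma:compact}
Let $\ph_k\in\mathcal X$. Suppose there are constants $e,K>0$ with
\[
\cE(\ph_k)\geq e,\qquad \diam(g_k)^2\sup|\Rm(g_k)|\leq K .
\]
Then a subsequence of $\ph_k$ converges in $\cM$.
\end{lemma}
\begin{proof}
Both hypotheses are scale invariant, so we may assume that $\diam(g_k)=1$. Then
\[
e\leq\cE(\ph_k)\leq K^2\,V(\ph_k)^{4/7},
\]
which bounds the volumes from below. Along a subsequence there are therefore diffeomorphisms $f_k:M_\infty\to M$ such that $f_k^*g_k$ converges smoothly to a metric $g_\infty$.

The form $f_k^*\ph_k$ is parallel for $f_k^*g_k$ and has length $\sqrt7$. So these forms are bounded in every $C^r$ norm. A further subsequence converges smoothly to a parallel $\G$-structure $\ph_\infty$ inducing $g_\infty$.

For all $k$ beyond some $k_0$, the forms $f_k^*\ph_k$ and $\ph_\infty$ induce the same orientation. Hence $f_k\circ f_{k_0}^{-1}\in\Diff^+(M)$. The pullbacks of $\ph_k$ by these diffeomorphisms converge in $\mathcal X$ to $(f_{k_0}^{-1})^*\ph_\infty$.
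\end{proof}

\subsection{The main theorem}

By Theorem~\ref{thm:joyce}, a line through $[\ph]$ in $H^3(M)$ has a unique maximal lift to $\cT$ through $\ph$. This lift is what we mean by the maximal deformation with the given periods.

\begin{thm} \label{thm:main}
Let $(M,\ph)$ be compact with holonomy $\G$, and let $0\neq\eta\in H^3(M)$ satisfy $p_1(M)\cdot\eta=0$. Let $\ph_t$, for $t_-<t<t_+$, be the maximal deformation of $\ph$ with $[\ph_t]=[\ph]+t\eta$.
\begin{enumerate}
\item[(i)] As $t\to t_\pm$, the structure $\ph_t$ leaves every compact subset of $\cM$.
\item[(ii)] If $\eta\cdot[\ps]\leq0$ then $t_+$ is finite, and if $\eta\cdot[\ps]\geq0$ then $t_-$ is finite. If $\eta\cdot[\ps]<0$, then
\[
t_+\leq-\frac{[\ph]\cdot[\ps]}{\eta\cdot[\ps]} .
\]
\item[(iii)] At each finite endpoint, $[\ph_t]$ tends to a nonzero class and
\[
\diam(g_t)^2\,\sup|\Rm(g_t)|\to\infty .
\]
\end{enumerate}
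\end{thm}
\begin{proof}
Divide $\ph$ and $\eta$ by $P([\ph])$. This changes none of the assertions, and makes $t\mapsto\ph_t$ a nonconstant maximal $D$-geodesic in $\cS$. Part (i) is then Proposition~\ref{prop:diverge}.

Write $u(t)=u(\ph_t)$. If $\eta\cdot[\ps]\leq0$, then Lemma~\ref{lemma:concave} gives $u'(0)\leq0$, and $u'(t)<0$ for $t>0$. A concave function that is positive on $[0,\infty)$ cannot have a negative derivative, so $t_+<\infty$. Replacing $\eta$ by $-\eta$ gives the statement about $t_-$. Concavity also gives
\begin{equation} \label{eq:tangent}
0<u(t)\leq u(0)+t\,u'(0).
\end{equation}
Together with the formula for $u'$ in~\eqref{eq:concave}, this proves the bound in (ii).

At a finite endpoint the limiting class satisfies $P=1$, so it is nonzero. By~\eqref{eq:tangent}, $u$ is bounded above near that endpoint. By~\eqref{eq:E}, $\cE$ is then bounded below by a positive constant. If $\diam(g_t)^2\sup|\Rm(g_t)|$ were bounded along a sequence tending to the endpoint, Lemma~\ref{lemma:compact} would give a subsequence converging in $\cM$. This contradicts (i).
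\end{proof}

\begin{rmk} \label{rmk:torus}
The theorem fails for flat structures, where $p_1=0$. On a torus $\R^7/\Lambda$ with the standard form $\ph_0$, consider the line $\ph_0+(s-1)e^{123}$ for $s>0$. This form is the pullback of $\ph_0$ by the linear map that is $s^{1/3}$ on the first three coordinates and $s^{-1/6}$ on the last four. Up to scale, the line is therefore the image of an orbit of a one-parameter subgroup on $\mathrm{SL}(7,\R)/\mathrm{SL}(7,\Z)$. By Poincar\'e recurrence, for almost every $\Lambda$ it returns to a fixed compact set along sequences $s\to0$ and $s\to\infty$.
\end{rmk}

\section{Applications to moduli spaces} \label{sec:applications}

\subsection{Noncompactness}

\begin{cor} \label{cor:noncompact}
Let $M$ be compact with holonomy $\G$. If $b^3(M)\geq2$, then no connected component of $\cM$ is compact. Moreover, $\diam^2\sup|\Rm|$ is unbounded on every component.
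\end{cor}
\begin{proof}
The space $\ker P$ has dimension $b^3(M)-1\geq1$. Apply Theorem~\ref{thm:main} at any point of the component, with any nonzero $\eta\in\ker P$.
\end{proof}

\subsection{Complete components}

The next result is an instance of the convexity of complete Hessian manifolds~\cite{SY}. We give a direct proof, using Minty's change of variables~\cite{Minty}.

\begin{thm} \label{thm:complete}
Let $\cS_0$ be a component of $\cS$ on which $\cG$ is complete. Then $\pi$ maps $\cS_0$ diffeomorphically onto a convex open subset of $\{P=1\}$. The function $\cE$ has at most one critical point on $\cS_0$. If it has one, then the stabilizer of $\cS_0$ in $\Gamma$ is finite.
\end{thm}
\begin{proof}
Identify $\{P=1\}$ with Euclidean space $\R^n$, and write $x:\cS_0\to\R^n$ for the period map. Let $F=-\log u$, and let $y:\cS_0\to\R^n$ be the gradient of $F$ in the local coordinates $x$. By~\eqref{eq:concave}, we have the inequality of quadratic forms
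\[
\langle\dd x,\dd y\rangle=D\dd F=\tfrac17\cG+(\dd F)^2\geq\tfrac17\cG .
\]
For $\lambda>0$ put $z_\lambda=x+\lambda y$. Then $|\dd z_\lambda|^2\geq4\lambda\langle\dd x,\dd y\rangle\geq\frac{4\lambda}7\cG$. So $z_\lambda$ is a local diffeomorphism that pulls the Euclidean metric back to a complete metric. It is therefore a covering map, and hence a diffeomorphism onto $\R^n$.

\emph{Injectivity.} Put $w=x-y$. We have $|\dd z_1|^2-|\dd w|^2=4\langle\dd x,\dd y\rangle>0$. Integrate along the segment that joins two distinct points $s,s'\in\cS_0$ in the coordinate $z_1$. This gives $|w(s)-w(s')|<|z_1(s)-z_1(s')|$, that is,
\begin{equation} \label{eq:monotone}
\langle x(s)-x(s'),\,y(s)-y(s')\rangle>0 .
\end{equation}
Thus $x$ is injective.

\emph{Convexity.} Let $q$ lie in the convex hull of the open set $x(\cS_0)$. Choose finitely many $s_j\in\cS_0$ such that the convex hull of the points $x_j=x(s_j)$ contains a closed ball of radius $r>0$ about $q$. Put $y_j=y(s_j)$.

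For $0<\lambda\leq1$, let $s_\lambda=z_\lambda^{-1}(q)$ and $y_\lambda=y(s_\lambda)$. Then $x(s_\lambda)=q-\lambda y_\lambda$, and~\eqref{eq:monotone} gives
\[
\langle q-x_j,y_\lambda\rangle\ \geq\ \lambda\big(|y_\lambda|^2-\langle y_\lambda,y_j\rangle\big)+\langle q-x_j,y_j\rangle\ \geq\ -C,
\]
with $C>0$ independent of $j$ and $\lambda$. Taking convex combinations over $j$ yields $r|y_\lambda|\leq C$. Hence $x(s_\lambda)\to q$ as $\lambda\to0$, and $z_1(s_\lambda)$ stays bounded. Since $z_1$ is a diffeomorphism onto $\R^n$, the points $s_\lambda$ accumulate at a point of $\cS_0$. At that point $x=q$, so the image is convex.

The function $u$ is now strictly concave on a convex domain, so it has at most one critical point. Such a point is fixed by the stabilizer of $\cS_0$. That group is then finite, because the action is proper.
\end{proof}

\subsection{Holonomy $\Spin$} \label{sec:spin7}

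Let $N$ be a compact oriented $8$-manifold that carries a holonomy $\Spin$ metric, oriented so that the Cayley form is self-dual. Let $\cS_N$ be the space of torsion-free $\Spin$-structures $\Phi$ that induce this orientation and satisfy $[\Phi]^2=1$, modulo $\Diff_0(N)$. Let $\cM_N$ be its quotient by the orientation preserving mapping class group. As before, this group acts properly.

We use the following facts from~\cite[Sections 10.6 and 10.7]{Joyce}.
\begin{enumerate}
\item[(a)] The manifold $N$ is simply connected with $\hat A(N)=1$, and every $\Phi\in\cS_N$ has holonomy $\Spin$.
\item[(b)] The space $\cS_N$ is a smooth manifold. The map $\Phi\mapsto[\Phi]$ identifies its tangent space at $\Phi$ with the anti-self-dual subspace $H^4_-\subset H^4(N)$. The $L^2$ metric is thus $\cG(\eta,\eta)=-\eta^2$.
\item[(c)] We have $-p_1(N)\cdot[\Phi]>0$. For $\alpha\in H^2(N)$ we have $-\alpha^2\cdot[\Phi]=\|\alpha\|^2$, the squared norm of the harmonic representative.
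\end{enumerate}
The characteristic numbers satisfy $7p_1^2-4p_2=5760\,\hat A$ and $4p_2-p_1^2=8\chi$. Hence
\begin{equation} \label{eq:p1sq}
p_1(N)^2=\tfrac43\big(\chi(N)+720\big).
\end{equation}

\begin{thm} \label{thm:spin7}
Let $v=-p_1(N)$, or let $v=-\alpha^2$ for a nonzero $\alpha\in H^2(N,\Q)$.
\begin{enumerate}
\item[(i)] If $v^2\leq0$, then no component of $\cM_N$ is compact.
\item[(ii)] If $v^2<0$, then every $\Phi\in\cS_N$ is the initial point of a path of length at most
\[
\arsinh\Big(\frac{v\cdot[\Phi]}{\sqrt{-v^2}}\Big)
\]
that leaves every compact subset of $\cM_N$. In particular no component is complete.
\end{enumerate}
For $v=-p_1(N)$, these hypotheses read $\chi(N)\leq-720$ and $\chi(N)<-720$, respectively.
\end{thm}
\begin{proof}
The last sentence is~\eqref{eq:p1sq}. Assume that $v^2\leq0$ and put $c=\sqrt{-v^2}$. By (c), the function $f(\Phi)=v\cdot[\Phi]$ is positive on $\cS_N$.

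At $\Phi$, split $v=v_++v_-$ into its self-dual and anti-self-dual parts. By (b) we have $|\nabla f|^2=-v_-^2$. The class $[\Phi]$ is self-dual with $[\Phi]^2=1$, so the Cauchy--Schwarz inequality gives $v_+^2\geq f^2$. Therefore
\begin{equation} \label{eq:gradient}
|\nabla f|^2=v_+^2-v^2\geq f^2+c^2>0 .
\end{equation}
Let $\gamma:[0,\ell)\to\cS_N$ be the maximal integral curve of $-\nabla f/|\nabla f|$ starting at $\Phi$. It has unit speed, and $f'\leq-\sqrt{f^2+c^2}$ along it.

Suppose first that $\ell<\infty$. Over a given compact subset of $\cM_N$, there is an $\varepsilon>0$ such that all closed $\varepsilon$-balls in $\cS_N$ are compact. This is because $\cG$ is invariant under the mapping class group. If $\gamma(s)$ lay over that subset for some $s>\ell-\varepsilon$, then the rest of $\gamma$ would stay in a compact ball, contradicting maximality. So $\gamma$ leaves every compact subset of $\cM_N$.

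If $c>0$, then the positive function $\arsinh(f/c)$ decreases along $\gamma$ at a rate of at least $1$. Hence $\ell\leq\arsinh(f(\Phi)/c)$, which proves (ii).

It remains to prove (i) when $\ell=\infty$. In that case $f(\gamma(s))\leq f(\Phi)e^{-s}\to0$. So it is enough to show that $f$ has a positive lower bound over each compact subset of $\cM_N$. For $v=-p_1(N)$ this holds because $f$ descends to a continuous function on $\cM_N$. For $v=-\alpha^2$ we may rescale $\alpha$ to be integral. By (c), $f$ is then at least the squared length of a shortest nonzero vector in the lattice $H^2(N,\Z)$. That length is a positive continuous function on $\cM_N$.
\end{proof}

\begin{rmk}
We do not know whether Theorem~\ref{thm:spin7}(i) remains true with its hypothesis replaced by $b^4_-(N)>0$. The proof for $\G$ does not carry over, because the periods of $\Spin$-structures generally do not fill an open subset of $H^4(N)$. Nor do we exhibit a manifold that satisfies the strict inequality in Theorem~\ref{thm:spin7}(ii).
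\end{rmk}

\end{document}
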